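\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\LJ}{LJ}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Kirillov's conjecture for inner forms of $GL(n)$ via opposite mirabolic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central division algebra over a local field. We prove that every irreducible unitary representation of $GL_m(D)$ restricts to the mirabolic subgroup as a finite multiple of a single irreducible representation. This is the form that Kirillov's conjecture takes for inner forms, where irreducibility itself is false. Over a non-archimedean field we determine the irreducible representation and its multiplicity for the whole unitary dual. We also prove a functional equation, with an operator-valued $\gamma$-factor, for $GL_m(D)\times GL_{m-1}(D)$ over such a field, and deduce the analogue of the Gelfand--Kazhdan conjecture on Kirillov models.
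\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a local field, archimedean or not and of any characteristic, and let $D$ be a central division algebra of dimension $d^2$ over $F$. Put $G_m=GL_m(D)$, and let $P_m$ be the \emph{mirabolic} subgroup of matrices with last row $(0,\dots,0,1)$. The subject of this paper is the restriction to $P_m$ of an irreducible representation $\pi$ of $G_m$.

When $D=F$, two classical theorems govern this restriction. Kirillov \cite{Kir} conjectured that $\pi|_{P_m}$ is irreducible whenever $\pi$ is unitary. This was proved by Bernstein \cite{Ber84} for non-archimedean $F$, by Sahi \cite{Sahi} for $F=\C$, and by Baruch \cite{Bar} for both archimedean fields. Gelfand and Kazhdan \cite{GK} conjectured, for non-archimedean $F$, that a Whittaker function of a generic $\pi$ is determined by its restriction to $P_m$. This was proved by Bernstein and Zelevinsky \cite{BZ}, and again by Jacquet and Shalika \cite{JS}. The first theorem is a basic input to the classification of the unitary dual. The second provides the Kirillov model used in the theory of Rankin--Selberg convolutions.

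When $D\neq F$, Kirillov's conjecture is false as it stands. It fails already for $m=1$, and for the unitary principal series in every rank. Whittaker models are not unique, and transposition does not preserve the group. The unitary dual of $G_m$ was accordingly determined by other means \cite{Vog,Tad90,BR04,Sec,BHLS}, which leave open the question of what $\pi|_{P_m}$ is. For $m=2$, Prasad and Raghuram \cite{PR} developed a vector-valued Kirillov theory over non-archimedean fields, and the real case falls under the work of Liu, Oshima and Yu \cite{LOY} on $\mathrm{Spin}(N,1)$. We know of no general answer for $m\geq 3$.

Our main result, Theorem~\ref{main}, answers the question for all $F$, $D$ and $m$. The irreducible unitary representations of $P_m$ have the form $J_k(\tau)$, where $1\leq k\leq m$ and $\tau$ is an irreducible unitary representation of $G_{m-k}$ (see Subsection~\ref{mackey}). We prove that for each irreducible unitary $\pi$ there are a single pair $(k,\tau)$ and an integer $c\geq 1$ such that
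\begin{equation}\label{eq-main}
\pi|_{P_m}\cong J_k(\tau)^{\oplus c}.
\end{equation}
Thus Kirillov's conjecture fails only by a finite multiplicity. In particular, the \emph{adduced representation} $\tau$, introduced in \cite{Sahi} for $D=F$, exists for every inner form. We also obtain the branching law
\begin{equation}\label{eq-branch}
\pi|_{G_{m-1}}\cong(\tau\times\Gamma_{k-1})^{\oplus c},
\end{equation}
where $\Gamma_{k-1}$ is the unitary Gelfand--Graev representation of $G_{k-1}$ and $\times$ is parabolic induction.

Bernstein and Baruch prove that certain $P_m$-invariant distributions are $G_m$-invariant. Such a statement forces $c=1$, so it is not available here. We argue instead with the two opposite mirabolic subgroups that contain $G_{m-1}$. After the preliminaries of Section~\ref{prelim}, we show in Subsection~\ref{finite} that $\pi$ has finite length on each of them. In Subsection~\ref{disjoint} we show that inequivalent irreducible representations of a mirabolic subgroup have \emph{disjoint} restrictions to $G_{m-1}$. Hence the two subgroups have the same isotypic subspaces, and these are stable under $G_m$.

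Two ingredients of this argument have precedents for $D=F$. Jacquet and Shalika \cite{JS} play the two mirabolic subgroups against each other by means of the local functional equation. Venkatesh \cite{Ven} studies restriction to smaller general linear groups by passing through $P_m$, with Kirillov's conjecture as an input. We use that relation in the reverse direction.

In the last two sections $F$ is non-archimedean. In Section~\ref{compute} we read off $k$, $\tau$ and $c$ from the place of $\pi$ in Tadi\'c's classification (Theorem~\ref{explicit}). In Section~\ref{RS} we drop unitarity. There we attach an operator-valued $\gamma$-factor to a pair of irreducible representations of $G_m$ and $G_{m-1}$ (Theorem~\ref{fe}), and we prove the Gelfand--Kazhdan statement for every $D$ (Theorem~\ref{model}). For the Hamilton quaternions we prove \eqref{eq-main} and \eqref{eq-branch}, but we do not compute the triple $(k,\tau,c)$.

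\section{The General Linear Group and its Mirabolic Subgroup}\label{prelim}
\subsection{Some generalities}\label{gen}
We take $G_0$ to be the trivial group and embed $G_{n-1}$ in $G_n$ by $g\mapsto\diag(g,1)$. Put $\nu(g)=|\Nrd g|_F$ and $|g|=\nu(g)^d$, so that $|g|$ is the module of $g\in G_n$ acting on $D^n$. Let $U_n$ be the group of upper unitriangular matrices. Fix a non-trivial unitary character $\psi_F$ of $F$, and put
\[
\psi(u)=\psi_F\Big(\Trd\sum_{i=1}^{n-1}u_{i,i+1}\Big),\quad u\in U_n;\qquad \Gamma_n=\Ind_{U_n}^{G_n}\psi .
\]
Here $\Ind$ is unitary induction. All Hilbert spaces are separable. We write $\pi_1\times\pi_2$ for normalized induction from a block upper triangular parabolic subgroup, for unitary and smooth representations alike.

Let $R$ be the direct sum over $n\geq0$ of the Grothendieck groups of admissible representations of $G_n$ of finite length. It is a commutative ring under $\times$, and an irreducible unitary representation is determined by its class in $R$. We use the following known facts.
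\begin{enumerate}
\item[(a)] If $\pi_1$ and $\pi_2$ are irreducible and unitary, then $\pi_1\times\pi_2$ is irreducible. See \cite{Ber84,Sec,BHLS} for non-archimedean $F$, and \cite{Vog,BR10} for archimedean $F$.
\item[(b)] The ring $R$ is the polynomial ring over $\Z$ on the irreducible essentially square-integrable representations of the groups $G_n$, $n\geq1$. This follows from (a) and the Langlands classification; see \cite{Tad90,BR10}.
\item[(c)] The group $G_n$ is of type I. Its Plancherel measure is carried by countably many families
\[
\nu^{it_1}\delta_1\times\dots\times\nu^{it_a}\delta_a,\qquad (t_1,\dots,t_a)\in\mathbb R^a,
\]
with each $\delta_i$ unitary and square-integrable modulo the center. On each family it is absolutely continuous with respect to Lebesgue measure. See \cite{Ber74,HC,Wald}.
\end{enumerate}

Every unitary representation $\alpha$ of $G_n$ has a central decomposition
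\begin{equation}\label{central}
\alpha=\int_{\widehat G_n}^{\oplus}\tau\otimes M_\tau\,d\mu(\tau),
\end{equation}
with non-zero multiplicity spaces $M_\tau$. Two representations are disjoint if and only if their measures are mutually singular \cite{Dix}. We will need the Gelfand--Kostyuchenko method in the following form (see \cite[\S1]{Ber88}).

\begin{lemma}\label{pointwise}
Let $\Lambda:\V\to\alpha$ be a linear map. Assume either that $\V$ has countable dimension, or that $\V$ is a nuclear Fr\'echet space and $\Lambda$ is continuous. Then there are linear maps $\Lambda_\tau:\V\to\tau\otimes M_\tau$, continuous in the second case, such that each $\Lambda v$ is represented by $\tau\mapsto\Lambda_\tau v$.

If $\Lambda$ has dense image, then so has almost every $\Lambda_\tau$. If $\Lambda$ intertwines a smooth action of a closed subgroup of some $G_m$ on $\V$ with a decomposable unitary action on $\alpha$, then almost every $\Lambda_\tau$ is equivariant.
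\end{lemma}

\subsection{Unitary representations of the mirabolic subgroup}\label{mackey}
For $n\geq2$ we have $P_n=G_{n-1}\ltimes V_n$, where $V_n\cong D^{n-1}$ is the last column. The pairing $(y,v)\mapsto\psi_F(\Trd(yv))$ identifies the dual of $V_n$ with the space of row vectors. So $G_{n-1}$ has two orbits on this dual, and the stabilizer of $\theta=\psi|_{V_n}$ is $P_{n-1}$.

By Mackey's theory \cite{Mac}, a unitary representation of $P_n$ is uniquely the sum of a representation inflated from $G_{n-1}$ and a representation
\[
I(\beta)=\Ind_{P_{n-1}V_n}^{P_n}(\beta\otimes\theta),
\]
where $\beta$ is a unitary representation of $P_{n-1}$. The functor $I$ is fully faithful. To iterate this, put
\[
N_k=\left\{\begin{pmatrix}I_{m-k}&x\\&u\end{pmatrix}:u\in U_k\right\},\qquad S_k=G_{m-k}\ltimes N_k\qquad(1\leq k\leq m).
\]
Let $\psi_k$ be the character of $N_k$ that sends the displayed matrix to $\psi(u)$. For a unitary representation $\alpha$ of $G_{m-k}$, put
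\[
J_k(\alpha)=\Ind_{S_k}^{P_m}(\alpha\otimes\psi_k).
\]
Its elements are $\alpha$-valued functions on $P_m$ satisfying
\begin{equation}\label{transform}
f(gnp)=|g|^{(k-1)/2}\psi_k(n)\alpha(g)f(p),\qquad g\in G_{m-k},\ n\in N_k,\ p\in P_m.
\end{equation}
Then every unitary representation of $P_m$ has the form $\bigoplus_{k=1}^mJ_k(\alpha_k)$, and the $\alpha_k$ are unique up to equivalence. In particular the $J_k(\tau)$, with $\tau$ irreducible, are irreducible and pairwise inequivalent.

\begin{lemma}\label{restrict}
\begin{enumerate}
\item[(i)] We have $J_k(\alpha)|_{G_{m-1}}\cong\alpha\times\Gamma_{k-1}$.
\item[(ii)] The regular representation $L^2(G_n)$ is a multiple of $\Gamma_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $S_k$ contains $V_m$, so $P_m=S_kG_{m-1}$. The restriction in (i) is therefore induced from $S_k\cap G_{m-1}$. This group is the product of $G_{m-k}\times U_{k-1}$ with the unipotent radical of the parabolic subgroup of type $(m-k,k-1)$, and $\psi_k$ is trivial on that radical. Induction in stages gives (i).

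For (ii) it is enough to show that $L^2(P_n)$ is a multiple of $\Ind_{U_n}^{P_n}\psi$. This is clear for $n=1$. For $n\geq2$ we have
\[
L^2(P_n)=\Ind_{V_n}^{P_n}L^2(V_n)=\int_{\widehat V_n}^{\oplus}\Ind_{V_n}^{P_n}\chi\,d\chi.
\]
Every $\chi\neq1$ is conjugate to $\theta$. Hence $L^2(P_n)$ is a multiple of $\Ind_{V_n}^{P_n}\theta=I(L^2(P_{n-1}))$, and we conclude by induction on $n$.
\end{proof}

\subsection{Derivatives}\label{der}
In this subsection $F$ is non-archimedean. For a smooth representation $\pi$ of $G_n$, let $\Wh(\pi)$ be its space of $(U_n,\psi)$-coinvariants, and put $w(\pi)=\dim\Wh(\pi)$. The functor $\Wh$ is exact. For representations of finite length, $w(\pi)$ is finite and
\[
w(\pi_1\times\pi_2)=w(\pi_1)w(\pi_2);
\]
see \cite{BH}, which treats arbitrary reductive groups. Thus $w:R\to\Z$ is a ring homomorphism.

For a smooth representation $\xi$ of $P_m$, let $\xi^{[k]}$ be its space of $(N_k,\psi_k)$-coinvariants, with $g\in G_{m-k}$ acting by $|g|^{-(k-1)/2}\xi(g)$. Let $j_k$ be the smooth compact induction from $S_k$ to $P_m$, normalized as in \eqref{transform}. Both functors are exact, and
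\begin{equation}\label{orth}
j_k(\alpha)^{[k]}\cong\alpha,\qquad j_k(\alpha)^{[k']}=0\quad\text{for }k'\neq k.
\end{equation}
There is a natural filtration
\begin{equation}\label{filt}
0=\xi_{m+1}\subset\xi_m\subset\dots\subset\xi_1=\xi,\qquad \xi_k/\xi_{k+1}\cong j_k(\xi^{[k]}).
\end{equation}
These statements are proved in \cite[\S3]{BZ} for $D=F$. The proofs use only the description of the two orbits in Subsection~\ref{mackey}, so they apply to any $D$.

Now let $\pi$ be a representation of $G_m$ of finite length, and put
\[
\pi^{(k)}=|\cdot|^{-1/2}\pi^{[k]}\quad(1\leq k\leq m),\qquad\pi^{(0)}=\pi.
\]
The \emph{derivative} $\pi^{(k)}$ is obtained from the normalized Jacquet module of type $(m-k,k)$ by applying $\Wh$ in the second factor. Hence it has finite length. By the geometric lemma, the sum of these Jacquet modules is a ring homomorphism $R\to R\otimes R$ (see \cite{Tad90}). Composing it with $\mathrm{id}\otimes w$, we see that
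\[
\mathcal D:R\longrightarrow R,\qquad\mathcal D(\pi)=\sum_k\pi^{(k)},
\]
is a ring homomorphism. We call $\pi^{(k)}$ its component of order $k$.

\section{The Restriction of a Unitary Representation}
Let $(\pi,\HH)$ be an irreducible unitary representation of $G_m$, and let $\V$ be its space of smooth vectors. Write
\[
\pi|_{P_m}=\bigoplus_{k=1}^mJ_k(\alpha_k).
\]

\subsection{Finite length}\label{finite}
Fix $k$, and let $T:\HH\to J_k(\alpha_k)$ be the projection. For $v\in\V$, the vector $Tv$ is smooth for $P_m$. If $F$ is non-archimedean, it is therefore a locally constant function on $P_m$. If $F$ is archimedean, it is a smooth function, and its value at a point depends continuously on $v\in\V$ by \cite[\S5]{Pou}. In both cases we may define
\[
\Lambda:\V\longrightarrow\alpha_k,\qquad\Lambda(v)=(Tv)(1).
\]
Then $(Tv)(p)=\Lambda(\pi(p)v)$ for $p\in P_m$, and by \eqref{transform}
\begin{equation}\label{equiv}
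\Lambda(\pi(gn)v)=|g|^{(k-1)/2}\psi_k(n)\alpha_k(g)\Lambda(v),\qquad g\in G_{m-k},\ n\in N_k.
\end{equation}
The image of $\Lambda$ is dense. Indeed, its closure is a subrepresentation $\alpha'$ of $\alpha_k$, and $J_k(\alpha')$ contains the dense subspace $T\V$ of $J_k(\alpha_k)$.

\begin{proposition}\label{length}
Each $\alpha_k$ is a finite direct sum of irreducible representations.
\end{proposition}

\begin{proof}
Suppose first that $F$ is non-archimedean. By \eqref{equiv}, $\Lambda$ factors through a $G_{m-k}$-map $\V^{[k]}\to\alpha_k$. So $\alpha_k$ has a dense smooth subrepresentation of finite length. That subrepresentation is admissible, hence an orthogonal sum of finitely many irreducible ones. The assertion follows by taking closures.

Now suppose that $F$ is archimedean. We have $U_m=U_{m-k}\ltimes N_k$. Let $\chi$ be the character of $U_m$ that is trivial on the first factor and equals $\psi_k$ on the second. The Harish-Chandra module of $\pi$ is finitely generated over the enveloping algebra of $\mathrm{Lie}(U_m)$ \cite[\S3.7]{Wal}, say by $N$ elements. It is dense in $\V$. Therefore the space of continuous $(U_m,\chi)$-equivariant functionals on $\V$ has dimension at most $N$.

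Decompose $\alpha_k$ as in \eqref{central}. The space $\V$ is nuclear, so Lemma~\ref{pointwise} applies to $\Lambda$, after we twist the action of $G_{m-k}$ on $\V$ by $|\cdot|^{-(k-1)/2}$. We obtain a conull set $\Omega\subset\widehat G_{m-k}$ such that, for $\tau\in\Omega$, the map $\Lambda_\tau$ is continuous, has dense image and satisfies \eqref{equiv}.

Choose distinct $\tau_1,\dots,\tau_p\in\Omega$ and finite-dimensional subspaces $M_i\subset M_{\tau_i}$. Composing the $\Lambda_{\tau_i}$ with orthogonal projections gives a map
\[
\Lambda':\V\longrightarrow\beta=\bigoplus_{i=1}^p\tau_i\otimes M_i.
\]
The closure of its image is a subrepresentation of $\beta$, so it is the sum of its isotypic parts. It projects densely to each summand, and hence equals $\beta$.

Being continuous and equivariant, $\Lambda'$ maps $\V$ continuously to the space $\beta^\infty$ of smooth vectors. Its image is stable under the isotypic projections of a maximal compact subgroup of $G_{m-k}$. The isotypic subspaces of $\beta$ are finite-dimensional, so they all lie in the image. Thus $\Lambda'(\V)$ is dense in $\beta^\infty$.

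By the theorems of Casselman and Wallach \cite[\S3.8 and \S11.6]{Wal}, each $\tau_i^\infty$ embeds continuously in a principal series representation. Evaluation at the identity is then a non-zero continuous $U_{m-k}$-invariant functional on $\tau_i^\infty$. So $\beta^\infty$ carries $\sum_i\dim M_i$ linearly independent functionals of this kind. Their pullbacks to $\V$ are $(U_m,\chi)$-equivariant, and they are linearly independent by density. We conclude that
\[
\sum_{i=1}^p\dim M_i\leq N.
\]
As the choices were arbitrary, $\Omega$ is finite and $M_\tau$ is finite-dimensional for each $\tau\in\Omega$.
\end{proof}

\subsection{Disjointness}\label{disjoint}
The next proposition shows that the pair $(k,\tau)$ can be recovered from any non-zero $G_{m-1}$-subrepresentation of $J_k(\tau)$.

\begin{proposition}\label{prop-disjoint}
Let $0\leq j,j'\leq n$, and let $\tau$ and $\tau'$ be irreducible unitary representations of $G_{n-j}$ and $G_{n-j'}$. If the representations
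\[
\tau\times L^2(G_j)\quad\text{and}\quad L^2(G_{j'})\times\tau'
\]
of $G_n$ are not disjoint, then $j=j'$ and $\tau\cong\tau'$.
\end{proposition}

\begin{proof}
We use the facts (a), (b) and (c) of Subsection~\ref{gen}. By (b), only finitely many irreducible square-integrable representations divide the product $\tau\tau'$ in $R$. Let $B$ be the set of these. Let $\Omega_j\subset\widehat G_j$ be the set of products $\delta_1\times\dots\times\delta_a$ of unitary square-integrable representations with no $\delta_i$ in $B$. For $j=0$ it consists of the empty product. For a given $\delta$, the central character shows that $\nu^{it}\delta\in B$ for at most countably many $t$. So by (c), $\Omega_j$ is conull for the Plancherel measure $\mu_j$.

Induction commutes with direct integrals. Hence $\tau\times L^2(G_j)$ is the integral, against $\mu_j$, of multiples of the representations $\tau\times\sigma$. These are irreducible by (a). The measure class in its central decomposition is therefore the image of that of $\mu_j$ under $\sigma\mapsto\tau\times\sigma$. The same holds for $L^2(G_{j'})\times\tau'$.

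After removing null sets, we may assume that $\Omega_j$, $\Omega_{j'}$ and the two maps are Borel. If their images in $\widehat G_n$ were disjoint, these analytic sets would be separated by a Borel set. The two representations would then be disjoint. So there are $\sigma=\delta_1\times\dots\times\delta_a\in\Omega_j$ and $\sigma'=\delta_1'\times\dots\times\delta_b'\in\Omega_{j'}$ such that
\[
\tau\,\delta_1\cdots\delta_a=\tau'\,\delta_1'\cdots\delta_b'\qquad\text{in }R.
\]
The $\delta_i$ and $\delta_i'$ are prime elements of the polynomial ring $R$, and none of them divides $\tau$ or $\tau'$. Unique factorization gives $\sigma=\sigma'$. Therefore $j=j'$ and $\tau=\tau'$.
\end{proof}

\subsection{The opposite mirabolic subgroup}\label{opposite}
Let $\overline P_m$ be the group of matrices with last column ${}^t(0,\dots,0,1)$. It contains $G_{m-1}$. For $m\geq2$, the groups $P_m$ and $\overline P_m$ generate $G_m$, since the group they generate contains $G_1$ and all elementary matrices.

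The map $g\mapsto{}^tg^{-1}$ is an isomorphism $GL_m(D)\to GL_m(D^{\rm op})$. It carries $\overline P_m$ to the mirabolic subgroup and respects the subgroups $G_n$. It also exchanges upper and lower parabolic subgroups. We may thus apply Proposition~\ref{length} and Lemma~\ref{restrict} to $D^{\rm op}$ and transport the result. This gives a finite orthogonal decomposition
\begin{equation}\label{dec-bar}
\HH=\bigoplus_{(k,\tau)}\overline\HH_{k,\tau}
\end{equation}
into $\overline P_m$-stable subspaces, indexed by distinct pairs $(k,\tau)$ with $\tau\in\widehat G_{m-k}$. As a representation of $G_{m-1}$, the space $\overline\HH_{k,\tau}$ embeds in a multiple of $L^2(G_{k-1})\times\tau$.

\begin{theorem}\label{main}
Let $D$ be a central division algebra over a local field, and let $\pi$ be an irreducible unitary representation of $G_m$, $m\geq1$. There are a unique $k\in\{1,\dots,m\}$, a unique $\tau\in\widehat G_{m-k}$ and a unique integer $c\geq1$ such that
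\[
\pi|_{P_m}\cong J_k(\tau)^{\oplus c}.
\]
In particular, the commutant of $\pi(P_m)$ is the matrix algebra $M_c(\C)$, and
\[
\pi|_{G_{m-1}}\cong(\tau\times\Gamma_{k-1})^{\oplus c}.
\]
\end{theorem}

\begin{proof}
For $m=1$ the group $P_1$ is trivial and $\pi$ is finite-dimensional, so assume $m\geq2$. By Proposition~\ref{length}, we have a finite decomposition
\[
\HH=\bigoplus_{(k,\tau)}\HH_{k,\tau},
\]
where $\HH_{k,\tau}$ is a finite multiple of $J_k(\tau)$. By Lemma~\ref{restrict}, its restriction to $G_{m-1}$ embeds in a multiple of $\tau\times L^2(G_{k-1})$.

Compare this with \eqref{dec-bar}. The orthogonal projection $\HH_{k,\tau}\to\overline\HH_{k',\tau'}$ commutes with $G_{m-1}$. By Proposition~\ref{prop-disjoint}, it vanishes unless $(k,\tau)=(k',\tau')$. Hence $\HH_{k,\tau}\subset\overline\HH_{k,\tau}$ for every pair. Both families of subspaces sum to $\HH$, so these inclusions are equalities.

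It follows that $\HH_{k,\tau}$ is stable under both $P_m$ and $\overline P_m$, and so under $G_m$. Since $\pi$ is irreducible, exactly one of these subspaces is non-zero. Uniqueness and the description of the commutant follow from Subsection~\ref{mackey}. The last assertion follows from Lemma~\ref{restrict}(i).
\end{proof}

\section{The Computation of $k$, $\tau$ and $c$}\label{compute}
From now on $F$ is non-archimedean. We use the same letter for an irreducible unitary representation and for its space of smooth vectors.

\subsection{The highest derivative}
For $D=F$ the following description goes back to Bernstein \cite{Ber84}.

\begin{proposition}\label{highest}
Let $\pi$ and $(k,\tau,c)$ be as in Theorem~\ref{main}. Then $k$ is the largest integer with $\pi^{(k)}\neq0$, and
\[
|\cdot|^{1/2}\pi^{(k)}\cong\tau^{\oplus c}.
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{main}, the projection $T$ of Subsection~\ref{finite} is injective. Since $(Tv)(p)=\Lambda(\pi(p)v)$, the map $\Lambda$ vanishes on no non-zero $P_m$-stable subspace of $\pi$. It induces a map $\pi^{[k]}\to\tau^{\oplus c}$ with dense image. This map is onto the smooth vectors, because $\tau$ is admissible.

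Let $k'$ be the largest integer with $\pi^{[k']}\neq0$, so that $k'\geq k$. By \eqref{filt}, $j_{k'}(\pi^{[k']})$ is a non-zero $P_m$-subrepresentation of $\pi$. If $k'>k$, then $\Lambda$ vanishes on it by \eqref{orth}. Therefore $k'=k$.

Finally, let $K$ be the kernel of $\pi^{[k]}\to\tau^{\oplus c}$. By \eqref{orth} again, $\Lambda$ vanishes on the subrepresentation $j_k(K)\subset j_k(\pi^{[k]})\subset\pi$. So $K=0$.
\end{proof}

\subsection{Segments}
Let $\rho$ be an irreducible supercuspidal representation of $G_t$, not necessarily unitary. Its Jacquet--Langlands transfer to $GL_{td}(F)$ is the essentially square-integrable representation attached to a segment of some length $s$. This segment consists of twists of a supercuspidal representation $\rho_0$ of $GL_e(F)$, where $es=td$. The integer $s$ divides $d$ (see \cite{Tad90,Bad07}). Put
\[
r=r(\rho)=d/s,\qquad\nu_\rho=\nu^s,\qquad\text{so that }|\cdot|=\nu_\rho^{\,r}.
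\]
If $y-x$ is a non-negative integer, let $Z[x,y]$ be the unique irreducible subrepresentation of
\[
\nu_\rho^x\rho\times\nu_\rho^{x+1}\rho\times\dots\times\nu_\rho^y\rho.
\]
Its \emph{length} is $y-x+1$. In $R$ we set $Z[x,y]=1$ if the length is $0$, and $Z[x,y]=0$ if the length is negative. Let $w_i=w_i(\rho)=w(Z[1,i])$ for $i\in\Z$.

The non-zero Jacquet modules of $Z[x,y]$ with two blocks are the $Z[x,y-i]\otimes Z[y-i+1,y]$ (see \cite{MS}). Twisting by a character does not change $w$. Therefore
\begin{equation}\label{Dseg}
\mathcal D(Z[x,y])=\sum_{i\geq0}w_i\,Z[x,y-i],
\end{equation}
where the $i$-th term has order $it$.

To find the top term we compare germ expansions. This method goes back to Prasad \cite{Pra}; compare also Cai \cite{Cai} for the case $i=r$ below. We use the following results of Henniart and Vign\'eras \cite{HV}, which hold in any characteristic. For a representation $\pi$ of $G_n$ of finite length, there are unique integers $\kappa_\pi(\lambda)$, indexed by the partitions $\lambda$ of $n$, such that
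\[
\pi\quad\text{and}\quad\sum_\lambda\kappa_\pi(\lambda)\,1_{G_{\lambda_1}}\times1_{G_{\lambda_2}}\times\cdots
\]
agree on all sufficiently small compact open subgroups. Moreover
\begin{equation}\label{germ}
\kappa_\pi(1,\dots,1)=w(\pi),\qquad\kappa_{\LJ(\Pi)}(\lambda)=\pm\kappa_\Pi(d\lambda).
\end{equation}
Here $\LJ$ is Badulescu's transfer from the Grothendieck group of $GL_{nd}(F)$ to that of $G_n$, and $d\lambda=(d\lambda_1,d\lambda_2,\dots)$.

\begin{lemma}\label{wi}
We have $w_r=1$, and $w_i=0$ for $i>r$.
\end{lemma}

\begin{proof}
Let $i\geq1$, and let $\Pi$ be the representation of $GL_{eis}(F)$ attached, in the same way as $Z[x,y]$, to a segment of length $is$ of twists of $\rho_0$. Up to a twist, the Zelevinsky--Aubert duals of $\Pi$ and $Z[1,i]$ are essentially square-integrable representations that correspond under Jacquet--Langlands. Since $\LJ$ commutes with this duality up to sign \cite{Bad07}, the class $\pm\LJ(\Pi)$ is a twist of $Z[1,i]$. By \eqref{germ},
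\[
w_i=|\kappa_\Pi(d,\dots,d)|.
\]
By the computation of the degenerate Whittaker models of $\Pi$ \cite{Zel,MW,HV}, the integer $\kappa_\Pi(\mu)$ vanishes unless $\mu$ dominates the partition $(is,\dots,is)$ with $e$ parts, and it equals $1$ at that partition. If $i>r$, then $is>d$ and dominance fails. If $i=r$, then $is=d$ and the two partitions coincide.
\end{proof}

\subsection{The unitary dual}
For $l\geq1$, let $\delta(\rho,l)$ be the essentially square-integrable quotient of $\nu_\rho^{(1-l)/2}\rho\times\dots\times\nu_\rho^{(l-1)/2}\rho$. For $j\geq1$, the \emph{Speh representation} $u(\rho,l,j)$ is the Langlands quotient of
\[
\nu_\rho^{(j-1)/2}\delta(\rho,l)\times\nu_\rho^{(j-3)/2}\delta(\rho,l)\times\dots\times\nu_\rho^{(1-j)/2}\delta(\rho,l).
\]
We put $u(\rho,l,0)=1$. By \cite{Tad90,BR04,Sec,BHLS}, every irreducible unitary representation of $G_m$ is a product of Speh representations. We allow $\rho$ to be non-unitary, so this includes the complementary series.

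Tadi\'c's character formula \cite{Tad06,Bad14} writes $u(\rho,j,l)$ as an $l\times l$ determinant of essentially square-integrable representations. The Zelevinsky--Aubert involution exchanges $u(\rho,j,l)$ and $u(\rho,l,j)$ \cite{BR07}. Together they give the identity
\begin{equation}\label{det}
u(\rho,l,j)=\det\big(Z[x_a,y_b]\big)_{1\leq a,b\leq l},\qquad x_a=a-\frac{l+j}2,\quad y_b=b+\frac{j-l}2-1,
\end{equation}
in $R$. The $(a,b)$ entry has length $j+b-a$. The identity also holds for $j=0$, where the matrix is unitriangular.

\begin{lemma}\label{speh}
The highest non-zero derivative of $u(\rho,l,j)$ has order $tl\min(j,r)$. Its class in $R$ is
\[
\begin{cases}
|\cdot|^{-1/2}u(\rho,l,j-r)&\text{if }j\geq r,\\
\det(w_{j+b-a})_{1\leq a,b\leq l}&\text{if }j<r.
\end{cases}
\]
\end{lemma}

\begin{proof}
Suppose $j\geq r$, and apply the homomorphism $\mathcal D$ to \eqref{det}. By \eqref{Dseg} and Lemma~\ref{wi}, each entry has no derivative of order greater than $rt$, and its derivative of order $rt$ is $Z[x_a,y_b-r]$. So $u(\rho,l,j)$ has no derivative of order greater than $lrt$. Its derivative of that order is
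\[
\det\big(Z[x_a,y_b-r]\big)=\nu_\rho^{-r/2}u(\rho,l,j-r),
\]
by \eqref{det} for $j-r$. This is the first formula. Taking $j=r$, we find $w(u(\rho,l,r))=1$.

Suppose $j<r$. Comparing Langlands data shows that $u(\rho,l,r)$ is a subquotient of a product of twists of $u(\rho,l,j)$ and $u(\rho,l,r-j)$. Since $\Wh$ is exact and $w$ is multiplicative, it follows that $w(u(\rho,l,j))\neq0$. The highest derivative thus has order $tlj$, and we obtain its value by applying $w$ to \eqref{det}.
\end{proof}

\begin{theorem}\label{explicit}
Let $\pi=u(\rho_1,l_1,j_1)\times\dots\times u(\rho_p,l_p,j_p)$ be an irreducible unitary representation of $G_m$, where $\rho_i$ is a supercuspidal representation of $G_{t_i}$. Put $r_i=r(\rho_i)$. Then $\pi|_{P_m}\cong J_k(\tau)^{\oplus c}$, where
\[
k=\sum_{i=1}^pt_il_i\min(j_i,r_i),\qquad
\tau=\prod_{j_i>r_i}u(\rho_i,l_i,j_i-r_i),\qquad
c=\prod_{j_i<r_i}\det\big(w_{j_i+b-a}(\rho_i)\big)_{1\leq a,b\leq l_i}.
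\]
In particular, $\pi|_{P_m}$ is irreducible whenever $j_i\geq r_i$ for all $i$.
\end{theorem}

\begin{proof}
Let $k'$, $\tau'$ and $c'$ denote the three right-hand sides. The map $\mathcal D$ is a ring homomorphism and $R$ is an integral domain. So the highest derivative of a product is the product of the highest derivatives. Lemma~\ref{speh} and Proposition~\ref{highest} now give $k=k'$ and $c\,\tau=c'\tau'$ in $R$.

Thus every constituent of $\tau'$ is isomorphic to $\tau$. But a product of irreducible representations has a constituent of multiplicity one, namely the one whose Langlands datum is the sum of the data of the factors. Hence $\tau'\cong\tau$ and $c'=c$.
\end{proof}

\begin{remark}
Let $D$ be a quaternion algebra, and let $\rho$ be an irreducible unitary representation of $D^\times$ of dimension $N>1$. Then $r=2$ and $(w_0,w_1,w_2)=(1,N,1)$. The multiplicity $c_l$ attached to $\delta(\rho,l)$ satisfies $c_{l+1}=Nc_l-c_{l-1}$, with $c_0=1$ and $c_1=N$. On the other hand, every $u(\rho,l,j)$ with $j\geq2$ remains irreducible on the mirabolic subgroup.
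\end{remark}

\section{The Rankin--Selberg Integrals and the Kirillov Model}\label{RS}
In Subsection~\ref{opposite} we compared the two mirabolic subgroups through the spectrum of $G_{m-1}$. For representations that need not be unitary, the comparison takes the form of a functional equation. We adapt the arguments of \cite{JPSS,JS}, replacing multiplicity one by a computation of the generic multiplicity.

\subsection{The functional equation}
Let $m\geq2$, and put $H=G_{m-1}$ and $U=U_{m-1}$. Let $\pi$ and $\pi'$ be irreducible smooth representations of $G_m$ and $H$. For $v\in\pi$, let $W_v(g)$ be the image of $\pi(g)v$ in $\Wh(\pi)$. For $v'\in\pi'$, let $W'_{v'}(h)$ be the image of $\pi'(h)v'$ in the space $\Wh'(\pi')$ of $(U,\psi^{-1})$-coinvariants. Put
\[
E=\Wh(\pi)\otimes\Wh'(\pi'),\qquad\eta=\begin{pmatrix}&1\\I_{m-1}&\end{pmatrix}.
\]
Then $\eta h\eta^{-1}=\diag(1,h)$ for $h\in H$. Let $\val(h)$ be the valuation of $\Nrd h$. For an indeterminate $X$, define
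\begin{align*}
\Psi(X,v,v')&=\int\limits_{U\backslash H}W_v(h)\otimes W'_{v'}(h)\,X^{\val(h)}\,dh,\\
\widetilde\Psi(X,v,v')&=\int\limits_{U\backslash H}W_v(\eta h)\otimes W'_{v'}(h)\,X^{\val(h)}\,dh.
\end{align*}

These make sense as formal series. Indeed, $v$ is fixed by an open subgroup of each simple root group. Hence $W_v(\diag(a_1,\dots,a_m))$ vanishes unless every difference $\val(a_i)-\val(a_{i+1})$ exceeds a constant depending on $v$. Now take $a_m=1$ and use the Iwasawa decomposition of $H$. It follows that on each set $\{\val(h)=n\}$ the function $W_v$ has compact support modulo $U$, and that it vanishes there for $n\ll0$. So $\Psi$ takes values in $E\otimes\C((X))$.

To treat $\widetilde\Psi$, compose the isomorphism $g\mapsto{}^tg^{-1}$ of Subsection~\ref{opposite} with conjugation by the long Weyl element of $H$. The composite carries $\eta^{-1}U_m\eta$ and $U$ to the upper unitriangular groups over $D^{\rm op}$. It inverts $\psi$ and changes the sign of $\val$. Thus $\widetilde\Psi$ is the integral $\Psi$ for the data $(D^{\rm op},\psi^{-1},X^{-1})$. In particular it takes values in $E\otimes\C((X^{-1}))$.

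We will use the following form of Frobenius reciprocity. For a smooth representation $\xi$ of $H$, the map $f\otimes x\mapsto\int_{U\backslash H}f(h)\xi(h)x\,dh$ induces an isomorphism of coinvariants
\begin{equation}\label{frob}
\big(C_c^\infty(U\backslash H,\psi)\otimes\xi\big)_H\cong\xi_{U,\psi^{-1}}.
\end{equation}

\begin{theorem}\label{fe}
The series $\Psi$ and $\widetilde\Psi$ are rational functions of $X$. There is a unique $\C(X)$-linear automorphism $\gamma(X,\pi\times\pi',\psi)$ of $E\otimes\C(X)$ such that
\[
\widetilde\Psi(X,v,v')=\gamma(X,\pi\times\pi',\psi)\,\Psi(X,v,v')
\]
for all $v\in\pi$ and $v'\in\pi'$.
\end{theorem}

\begin{proof}
Let $A=\C[X,X^{-1}]$, with $h\in H$ acting by $X^{\val(h)}$. For a smooth representation $\xi$ of $H$, consider the $A$-module
\[
M(\xi)=(\xi\otimes\pi'\otimes A)_H.
\]
The functor $M$ is right exact. A change of variables shows that $\Psi$ and $\widetilde\Psi$ define $A$-linear maps on $M(\pi)$. We study $M(\pi)$ by means of the filtration \eqref{filt}.

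The map $v\mapsto W_v|_H$ identifies the bottom term $\pi_m$ with $C_c^\infty(U\backslash H,\psi)\otimes\Wh(\pi)$. By \eqref{frob}, $\Psi$ therefore induces an isomorphism
\begin{equation}\label{bottom}
M(\pi_m)\cong E\otimes A.
\end{equation}

Let $k<m$. The restriction of $j_k(\pi^{[k]})$ to $H$ is compactly induced from $G_{m-k}\ltimes(N_k\cap H)$. By Frobenius reciprocity,
\[
M\big(j_k(\pi^{[k]})\big)\cong(Y\otimes A)_{G_{m-k}},
\]
where $Y$ is a twist of the tensor product of $\pi^{[k]}$ with the derivative of order $k-1$ of $\pi'$, taken with respect to $\psi^{-1}$. Both factors have finite length. If $\varpi$ is a uniformizer of $F$, the central element $z=\varpi I_{m-k}$ therefore satisfies $Q(z)=0$ on $Y$, for some polynomial $Q\neq0$. On $A$ it acts by $X^{d(m-k)}$, and on the coinvariants it acts trivially. So the module above is killed by the non-zero element $Q(X^{-d(m-k)})$ of $A$.

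It follows that $M(\pi_m)\to M(\pi)$ has torsion cokernel. Together with \eqref{bottom}, this shows that $\Psi$ takes values in $E\otimes\C(X)$. In the sequence
\[
M(\pi_m)\otimes_A\C(X)\longrightarrow M(\pi)\otimes_A\C(X)\xrightarrow{\ \Psi\ }E\otimes\C(X),
\]
the first map is surjective and the composite is bijective. So the second map is bijective.

The same argument for $D^{\rm op}$ shows that $\widetilde\Psi$ is rational and gives a second isomorphism between the same two spaces. The operator $\gamma=\widetilde\Psi\circ\Psi^{-1}$ is then the unique one with the stated property.
\end{proof}

\begin{remark}
If $D=F$ and both representations are generic, then $E$ is a line. With $q$ the residue cardinality and $X=q^{1/2-s}$, the operator $\gamma$ is then the Rankin--Selberg $\gamma$-factor of \cite{JPSS}, up to a sign.
\end{remark}

\subsection{The Kirillov model}
For $m=2$ the following theorem is due to Prasad and Raghuram \cite{PR}.

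\begin{theorem}\label{model}
Let $\pi$ be an irreducible smooth representation of $G_m$ with $\Wh(\pi)\neq0$. Then the map $v\mapsto W_v|_{P_m}$ is injective. Its image contains all smooth $(U_m,\psi)$-equivariant functions $P_m\to\Wh(\pi)$ with compact support modulo $U_m$.
\end{theorem}

\begin{proof}
We may assume $m\geq2$. The second assertion is the description of $\pi_m$ in \eqref{filt}. For the first, put
\[
\mathcal N=\{v:W_v(h)=0\text{ for all }h\in H\},\qquad
\overline{\mathcal N}=\{v:W_v(\eta h)=0\text{ for all }h\in H\}.
\]
Since $P_m=U_mH$, the space $\mathcal N$ is the kernel in question, and it is $P_m$-stable. Since $\overline P_m=(\eta^{-1}U_m\eta)H$, the space $\overline{\mathcal N}$ is $\overline P_m$-stable. We show that the two spaces coincide.

Let $v\in\mathcal N$. By Theorem~\ref{fe}, $\widetilde\Psi(X,v,v')=0$ for all irreducible $\pi'$ and all $v'\in\pi'$. Fix $n\in\Z$ and a linear form $\ell$ on $\Wh(\pi)$. Define $f(h)=\ell(W_v(\eta h))$ if $\val(h)=n$, and $f(h)=0$ otherwise. Then $f\in C_c^\infty(U\backslash H,\psi)$, and the coefficient of $X^n$ gives
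\[
\int\limits_{U\backslash H}f(h)W'_{v'}(h)\,dh=0.
\]
By \eqref{frob}, every $H$-invariant pairing of $C_c^\infty(U\backslash H,\psi)$ with an irreducible smooth representation kills $f$. Equivalently, $f$ is killed by every $H$-map from this space to an irreducible smooth representation.

Now apply Lemma~\ref{pointwise} to the inclusion $C_c^\infty(U\backslash H,\psi)\subset\Gamma_{m-1}$. Almost all components of $f$ in the central decomposition vanish, so $f=0$. As $n$ and $\ell$ were arbitrary, $v\in\overline{\mathcal N}$. The reverse inclusion is proved in the same way, since $\gamma$ is invertible.

Thus $\mathcal N$ is stable under $P_m$ and $\overline P_m$, and hence under $G_m$. It is a proper subspace because $\Wh(\pi)\neq0$. Therefore $\mathcal N=0$.
\end{proof}

\begin{remark}
Suppose that $\pi$ in Theorem~\ref{model} is unitary. Then Proposition~\ref{highest} gives $k=m$ and $c=w(\pi)$, and it identifies $\Wh(\pi)$ with the Hilbert space $\alpha_m$. For the resulting norm on $\Wh(\pi)$, Theorem~\ref{main} becomes the formula
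\[
\|v\|^2=\int\limits_{U\backslash H}\|W_v(h)\|^2\,dh,\qquad v\in\pi.
\]
This extends Bernstein's formula \cite{Ber84} for the invariant inner product in the Kirillov model to all inner forms.
\end{remark}

\end{document}
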